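\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Subsets of the discrete cube with arbitrary isoperimetric excess}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every \(\epsilon\geq0\), a nonempty set \(A\subset\{0,1\}^n\) with edge-boundary of size \(|A|(\log_2(2^n/|A|)+\epsilon)\) satisfies
\[|A\cap C|^2\geq 2^{-8\epsilon/3}|A||C|\]
for some subcube \(C\). Ellis's stability theorem requires \(\epsilon\) to be small, and the previous bounds for large \(\epsilon\) were doubly exponential. When \(|A|\) is a power of 2, we deduce an exact stability theorem in the optimal range \(\epsilon<1/2\), proving a conjecture of Ellis.

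We also show that for every \(\eta\in(0,1]\), some subcube \(C\) satisfies
\[|A\cap C|\geq 2^{-\eta\epsilon}|C|\quad\text{and}\quad |A\cap C|\geq 2^{-2^{O(1/\eta)}\epsilon}|A|.\]
This is sharp up to the implied constant. It implies the isoperimetric conjecture of Kahn and Kalai on density increments, for the uniform measure, together with Ellis's extension of it to non-monotone sets.
\end{abstract}

\section{Introduction}
Let \(Q_n\) be the graph on \(\{0,1\}^n\) in which two vectors are adjacent when they differ in a single coordinate. A \emph{subcube} is obtained by prescribing the values of some of the coordinates, its \emph{fixed} coordinates; their number is its \emph{codimension}. For \(A\subset\{0,1\}^n\), let \(e(A)\) be the number of edges inside \(A\), and let \(\partial A\), the \emph{edge-boundary}, be the set of edges with exactly one end in \(A\). The \emph{measure} of \(A\) is \(|A|/2^n\). Throughout, \(\log\) is to base 2, and
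\[h(x)=x\log(1/x),\qquad h(0)=0,\qquad H_2(x)=h(x)+h(1-x).\]

Let \(C_{n,k}\subset\{0,1\}^n\) consist of the binary expansions of \(0,1,\ldots,k-1\). Harper \cite{harper}, Lindsey \cite{lindsey}, Bernstein \cite{bernstein} and Hart \cite{hart} proved that \(|\partial A|\geq|\partial C_{n,k}|\) whenever \(|A|=k\). It follows that the \emph{excess}
\begin{equation}\label{eq:excess}
\epsilon(A):=\frac{|\partial A|}{|A|}-\log\frac{2^n}{|A|}=\log|A|-\frac{2e(A)}{|A|}
\end{equation}
of a nonempty set is non-negative. It vanishes precisely for subcubes, and we are concerned with how closely a set of given excess must resemble a subcube. After work of Friedgut, Kalai and Naor \cite{fkn} on sets of measure \(1/2\), Ellis settled this for very small excess.

\begin{theorem}[Ellis \cite{ellis}]\label{thm:ellis}
There is an absolute constant \(c>0\) such that whenever \(\epsilon(A)\leq c\), there is a subcube \(C\) for which \(\delta=|A\Delta C|/|A|\) satisfies \(\delta\leq3\epsilon(A)\) and \(h(\delta)-3\delta\leq\epsilon(A)\). If \(|A|\) is a power of 2, then \(h(\delta)\leq\epsilon(A)\).
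\end{theorem}

The constant \(c\) comes from an inequality of Talagrand on influences. Let \(f(\delta)\) be the infimum of \(\epsilon(A)\) over all sets \(A\) such that \(|A|\) is a power of 2 and \(|A\Delta C|\geq\delta|A|\) for every subcube \(C\). Ellis deduced that \(f(2^{-j})=j2^{-j}\) for all sufficiently large \(j\), and conjectured that this holds for every \(j\geq1\).

Theorem \ref{thm:ellis} has since been extended in two directions. Ellis, Keller and Lifshitz \cite{ekl} proved that a set of size \(k\) with \(|\partial A|\leq|\partial C_{n,k}|+l\) differs from a copy of \(C_{n,k}\) in \(O(l)\) points. Sets of large excess were studied by Keller and Lifshitz and, independently, by Keevash and Long \cite{keevashlong}, who obtained the next theorem with \((M/\delta)^2\) in place of \(M/\delta\).

\begin{theorem}[Keller, Lifshitz \cite{kellerlifshitz}]\label{thm:kl}
If \(\epsilon(A)\leq M\) and \(\delta>0\), then there is a union \(B\) of at most \(2^{2^{O(M/\delta)}}\) subcubes with \(|A\Delta B|\leq\delta|A|\).
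\end{theorem}

For approximation in symmetric difference, the double exponential is necessary. As a statement about a single subcube, however, Theorem \ref{thm:kl} gives only
\begin{equation}\label{eq:old}
|A\cap C|\geq2^{-2^{O(M)}}\max\{|A|,|C|\}.
\end{equation}
This is too weak for the following conjecture of Kahn and Kalai \cite{kahnkalai}, which we state for the uniform measure. For each \(L\) there should be \(L',\delta>0\) such that every increasing set of measure \(p\leq1/2\) with
\begin{equation}\label{eq:kk}
|\partial A|\leq L|A|\log(1/p)
\end{equation}
has density at least \((1+\delta)p\) in a subcube of codimension at most \(L'\log(1/p)\) whose fixed coordinates all equal 1. Ellis \cite{ellis} conjectured the same for arbitrary sets and arbitrary subcubes. Keevash, Lifshitz, Long and Minzer \cite{kllm} proved a variant for biased measures. Under (\ref{eq:kk}) it gives density \(p^{O(L)}\), which is not an increment when \(L\) is large.

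Our first result (Theorem \ref{thm:rough}) has no restriction on the excess. It says that every set \(A\) of excess \(\epsilon\) satisfies
\[|A\cap C|^2\geq2^{-8\epsilon/3}|A||C|\]
for some subcube \(C\). In particular, the factor in (\ref{eq:old}) can be replaced by \(2^{-8M/3}\). We use this to put both parts of Theorem \ref{thm:ellis} into exact form, with explicit ranges (Theorems \ref{thm:anysize} and \ref{thm:exact}). When \(|A|\) is a power of 2, the range is \(\epsilon<1/2\), which is best possible, and \(h(\delta)\) is replaced by the larger Takagi function \(T(\delta)\), which is attained at every admissible \(\delta\). Ellis's conjecture on \(f\) follows (Corollary \ref{cor:ellis}).

We then show (Theorem \ref{thm:dense}) that for any \(\eta\in(0,1]\), the subcube can be chosen so that \(A\) has density at least \(2^{-\eta\epsilon}\) in it, while it still contains a proportion \(2^{-2^{O(1/\eta)}\epsilon}\) of \(A\). Hence a set satisfying (\ref{eq:kk}) has density at least \(\sqrt p\) in a subcube of codimension \(2^{O(L)}\log(1/p)\). This proves both of the conjectures in the paragraph containing (\ref{eq:kk}); see Corollary \ref{cor:kk}.

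The proofs construct a random subcube containing a random point of \(A\), one coordinate at a time. Each coordinate is either fixed or left free. In the second case we condition on an auxiliary random bit in its place, and the choice of this bit is the main point. No hypercontractive inequality is needed.

Several ingredients come from earlier work. The recursion for the excess over the two sections of \(A\), and the edge count that turns a rough approximation into a precise one, are from \cite{ellis}. Entropy was applied to the excess in \cite{keevashlong}. The excess is the `dual total correlation' of the uniform measure on \(A\), and Austin \cite{austin} has decomposed measures of small dual total correlation into near-product measures, with error measured in normalized transportation distance. The idea of exploiting the large entropy of a sparse derivative is from Falik and Samorodnitsky \cite{falik} and Rossignol \cite{rossignol}.

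\section{Main results}
We use the standard properties of Shannon entropy \(H\), mutual information \(I\) and relative entropy \(\KL\); see \cite{cover}. Let \(X\) be a random point of \(\{0,1\}^n\), with any distribution, and write \(X_{-j}\) for \(X\) with its \(j\)th coordinate deleted. A \emph{random subcube around \(X\)} is a random subcube \(\bC\), jointly distributed with \(X\), such that \(X\in\bC\) always. Its \emph{deficiency} is
\[\df(X,\bC)=\E\dim\bC-H(X\mid\bC)\geq0.\]
Thus
\begin{equation}\label{eq:dim}
\E\dim\bC-H(X)=\df(X,\bC)-I(X;\bC).
\end{equation}
If \(X\) is uniform on \(A\), then \(H(X\mid\bC)\leq\E\log|A\cap\bC|\), so
\begin{equation}\label{eq:tosets}
\E\log\frac{|A|}{|A\cap\bC|}\leq I(X;\bC),\qquad
\E\log\frac{|\bC|}{|A\cap\bC|}\leq\df(X,\bC).
\end{equation}

We shall use two ways of passing from dimension \(n-1\) to dimension \(n\). Write \(X=(Y,Z)\), where \(Z\) is the last coordinate. Let \(W\) be a random bit, jointly distributed with \(Y\). Suppose that for each value of \(W\) we are given a random subcube around \(Y\) conditioned on that value. Together these form a random subcube \(\bC'\) around \(Y\), and their average deficiency is
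\[\df(Y,\bC'\mid W):=\E\dim\bC'-H(Y\mid\bC',W).\]
To \emph{fix} the last coordinate, take \(W=Z\) and \(\bC=\bC'\times\{Z\}\). Then
\begin{equation}\label{eq:fix}
\df(X,\bC)=\df(Y,\bC'\mid Z),\qquad I(X;\bC)=I(Y;\bC'\mid Z)+H(Z).
\end{equation}
To \emph{free} the last coordinate \emph{using \(W\)}, make \((W,\bC')\) conditionally independent of \(Z\) given \(Y\), and take \(\bC=\bC'\times\{0,1\}\). Then
\[H(X\mid\bC)\geq H(X\mid\bC',W)=H(Y\mid\bC',W)+H(Z\mid Y),\]
and therefore
\begin{equation}\label{eq:free}
\begin{split}
\df(X,\bC)&\leq\df(Y,\bC'\mid W)+1-H(Z\mid Y),\\
I(X;\bC)&\leq I(Y;\bC'\mid W)+I(Y;W).
\end{split}
\end{equation}

We also need the estimate
\begin{equation}\label{eq:gain}
H_2(\gamma)-a\geq\tfrac35\min\{a,1-a\}\qquad(0\leq a\leq2\gamma\leq1).
\end{equation}
Indeed, the left side is at least \(H_2(a/2)-a\). This is concave in \(a\), vanishes at \(0\) and \(1\), and equals \(0.311\ldots\) at \(1/2\).

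\begin{lemma}\label{lem:rough}
If \(X\) is uniform on a nonempty set \(A\subset\{0,1\}^n\), then there is a random subcube \(\bC\) around \(X\) with
\[I(X;\bC)+\df(X,\bC)\leq\tfrac83\epsilon(A).\]
\end{lemma}
\begin{proof}
We use induction on \(n\), the case \(n=0\) being trivial. Write \(X=(Y,Z)\), and let \(A_z=\{y:(y,z)\in A\}\). Let \(\gamma=\min_z\Prob(Z=z)\), and let \(a=2|A_0\cap A_1|/|A|\). Then \(a\leq2\gamma\) and \(H(Z\mid Y)=a\), so \(I(Y;Z)=H_2(\gamma)-a\). Since \(\log|A|=H(Z)+\E\log|A_Z|\) and \(e(A)=e(A_0)+e(A_1)+|A_0\cap A_1|\), we have
\begin{equation}\label{eq:recursion}
\epsilon(A)=\E\,\epsilon(A_Z)+I(Y;Z).
\end{equation}

If \(a\leq1/2\), fix the last coordinate. If \(a>1/2\), free it using a bit \(W\) such that \((Y,W)\) has the same distribution as \((Y,Z)\). In both cases \(Y\) is conditionally uniform on \(A_0\) or \(A_1\), and we take \(\bC'\) from the induction hypothesis. By (\ref{eq:fix}) or (\ref{eq:free}) respectively,
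\[I(X;\bC)+\df(X,\bC)\leq\tfrac83\E\,\epsilon(A_Z)+I(Y;Z)+\min\{a,1-a\}.\]
The last term is at most \(\frac53I(Y;Z)\) by (\ref{eq:gain}), and (\ref{eq:recursion}) completes the induction.
\end{proof}

This already gives a stability theorem for every value of the excess.

\begin{theorem}\label{thm:rough}
If \(A\subset\{0,1\}^n\) has excess \(\epsilon\), then there is a subcube \(C\) with
\[|A\cap C|^2\geq2^{-8\epsilon/3}|A||C|.\]
Any such subcube satisfies \(|A\Delta C|\leq(2^{8\epsilon/3}-1)|A|\).
\end{theorem}
\begin{proof}
For the first statement, add the inequalities in (\ref{eq:tosets}) and apply Lemma \ref{lem:rough}. For the second, put \(R=2^{8\epsilon/3}\) and \(x=|A\cap C|/|A|\). Then \(x\leq|C|/|A|\leq Rx^2\), so \(1/R\leq x\leq1\). By convexity,
\[|A\Delta C|/|A|\leq1+Rx^2-2x\leq\max\{1-1/R,\ R-1\}=R-1.\qedhere\]
\end{proof}

\begin{remark}\label{rem:majority}
The excess is additive under Cartesian products. The set \(S=\{000,100,010,001\}\) has excess \(1/2\), and the maximum of \(|S\cap C|^2/(|S||C|)\) over subcubes \(C\) is \(9/16\). The powers of \(S\) therefore show that the decay in Theorem \ref{thm:rough} must be exponential, and that \(8/3\) cannot be reduced below \(4\log(4/3)=1.66\ldots\).
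\end{remark}

For small excess we can be more precise, by counting edges as in \cite{ellis}. Given a subcube \(C\), write \(A'=A\cap C\), \(B=C\setminus A\) and \(D=A\setminus C\), and let \(\partial_C\) denote the edge-boundary within \(C\), so that \(\partial_CA'=\partial_CB\). A point outside \(C\) has at most one neighbour in \(C\). Hence
\begin{equation}\label{eq:split}
2e(A)\leq|A'|\dim C-|\partial_CA'|+2e(D)+2|D|.
\end{equation}

\begin{theorem}\label{thm:anysize}
If \(A\subset\{0,1\}^n\) has excess \(\epsilon\leq1/12\), then there is a subcube \(C\) for which \(\delta=|A\Delta C|/|A|\) satisfies \(\delta<1/6\) and
\[\delta\log(1/\delta)-(1-\delta)\log(1+\delta)\leq\epsilon.\]
\end{theorem}
\begin{proof}
Take \(C\) from Theorem \ref{thm:rough}, so that \(\delta\leq2^{2/9}-1<1/6\). Write \(|B|=b|A|\), \(|D|=d|A|\) and \(|C|=r|A|\). Then \(\delta=b+d\) and \(r=1+\delta-2d\). Substituting \(|\partial_CB|\geq|B|\log(|C|/|B|)\) and \(2e(D)\leq|D|\log|D|\) into (\ref{eq:split}) gives
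\[\epsilon\geq h(b)+h(d)-2d-(1-\delta)\log r.\]
By concavity, \(h(b)+h(d)\geq h(\delta)\) and
\[\log r\leq\log(1+\delta)-\frac{2d}{(1+\delta)\ln2}.\]
The result follows, because \((1-\delta)/(1+\delta)>5/7>\ln2\).
\end{proof}

\begin{remark}
The function of \(\delta\) in Theorem \ref{thm:anysize} is increasing on \([0,1/6]\), so the theorem is an upper bound for \(\delta\). Equality holds when \(A\) is obtained from a subcube \(C\) by deleting a subcube of size \(2^{-j}|C|\). For \(j\geq2\) no subcube is closer to \(A\) than \(C\), since every subcube \(C'\neq C\) has \(|C\Delta C'|\geq|C|/2\).
\end{remark}

We turn to sets whose size is a power of 2. The first step is to find a subcube of the correct dimension.

\begin{lemma}\label{lem:threefifths}
If \(|A|=2^t\) and \(\epsilon(A)<1/2\), then some \(t\)-dimensional subcube contains at least \(\frac35|A|\) points of \(A\).
\end{lemma}
\begin{proof}
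Suppose not. Take \(C\) from Theorem \ref{thm:rough}, and write \(|A'|=x|A|\) and \(|C|=r|A|\). Then \(x^2>2^{-4/3}r>0.39r\) and \(x\leq\min\{1,r\}\). Since \(r\) is a power of 2, we must have \(r\in\{1/2,1,2\}\). If \(r=1\), then \(x>3/5\), contrary to our assumption. We show that \(\epsilon(A)>1/2\) in the other two cases.

\medskip
\noindent\emph{Case 1: \(r=2\).} Here \(x>0.88\). Put \(q=|A'|/|C|=x/2\) and \(b=|\partial_CA'|/|C|\). As \(|D|\leq|A|/4\), we have \(2e(D)\leq(t-2)|D|\), and (\ref{eq:split}) gives
\[\epsilon(A)\geq2(b-q).\]
Let \(g\) be the indicator function of \(A'\) on the cube \(C\), with Fourier--Walsh coefficients \(\hat g(S)\). Then
\[\sum_{S\neq\emptyset}\hat g(S)^2=q(1-q),\qquad\sum_S|S|\hat g(S)^2=b/2.\]
The number \(|C||\hat g(\{i\})|\) is the difference between the numbers of points of \(A'\) in the two halves of \(C\) in direction \(i\). It is at most the number of edges of \(\partial_CA'\) in that direction, so \(\sum_i|\hat g(\{i\})|\leq b\). Each half contains fewer than \(\frac35|A|\) points of \(A\), so also \(|\hat g(\{i\})|\leq3/5-q\). Therefore
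\[b/2\geq2q(1-q)-\sum_i\hat g(\{i\})^2\geq2q(1-q)-(3/5-q)b,\]
and so
\[b\geq\frac{2q(1-q)}{11/10-q}>q+\frac14.\]
The last inequality says that \(-q^2+1.15q-0.275>0\). This holds at \(q=0.4\) and \(q=0.5\), and hence between them. Thus \(\epsilon(A)>1/2\).

\medskip
\noindent\emph{Case 2: \(r=1/2\).} Here \(x=1/2-s\), where \(0\leq s<0.06\). We may assume that \(C\) is obtained by setting the coordinates in a set \(J\) to 0. For \(z\in\{0,1\}^J\), let \(A_z\) be the set of points of \(A\) that agree with \(z\) on \(J\), and put \(\mu(z)=|A_z|/|A|\). Thus \(A_0=A'\). For adjacent \(z,z'\), at most \(\min\{|A_z|,|A_{z'}|\}\) edges join \(A_z\) to \(A_{z'}\). Applying (\ref{eq:excess}) to each nonempty \(A_z\), we obtain
\begin{equation}\label{eq:sections}
\epsilon(A)\geq x\,\epsilon(A')+\sum_zh(\mu(z))-2\sum_{zz'}\min\{\mu(z),\mu(z')\},
\end{equation}
where the last sum is over the edges of \(\{0,1\}^J\).

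Every non-negative function \(w\) on \(\{0,1\}^J\) with total mass \(m>0\) satisfies
\begin{equation}\label{eq:weighted}
2\sum_{zz'}\min\{w(z),w(z')\}\leq\sum_zh(w(z))-h(m).
\end{equation}
To see this, let \(V\) have distribution \(w/m\). The right side is \(mH(V)\), which is at least \(m\sum_jH(V_j\mid V_{-j})\); now use \(H_2(\gamma)\geq2\min\{\gamma,1-\gamma\}\).

Put \(\tau=3/5-x=1/10+s\), so that \(\tau<x\). By our assumption, \(\mu(z)<\tau\) for every neighbour \(z\) of 0. Lowering \(\mu(0)\) from \(x\) to \(\tau\) therefore changes none of the minima in (\ref{eq:sections}), and leaves total mass \(3/5+2s\). Applying (\ref{eq:weighted}) to the lowered function gives
\[\epsilon(A)\geq x\,\epsilon(A')+h(x)-h(1/10+s)+h(3/5+2s).\]
Since \(|B|=s|A|\), the edge-isoperimetric inequality for \(B\) in \(C\) gives
\[x\,\epsilon(A')\geq s\log\frac1{2s}-x\log\frac1{2x}=h(s)-s-h(x)+x.\]
Hence
\[\epsilon(A)\geq\tfrac12+h(s)-2s-h(1/10+s)+h(3/5+2s).\]
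Now \(h(s)\geq4s\), because \(s<1/16\). The tangent to \(h\) at \(1/10\) gives \(h(1/10+s)\leq1/3+2s\). Finally, \(h(3/5+2s)\geq h(0.72)>1/3\). Thus \(\epsilon(A)>1/2\).
\end{proof}

Define a function \(T\) on the dyadic rationals in \([0,1]\) by
\[T(k/2^n)=|\partial C_{n,k}|/2^n.\]
This is well defined, since \(C_{n+1,2k}\) is a copy of \(C_{n,k}\times\{0,1\}\). It is known to coincide with the Takagi function (see, for example, \cite{lev}). We need only the relations
\begin{equation}\label{eq:takagi}
T(x)\geq h(x),\qquad T(1-x)=T(x),\qquad2T(x/2)=T(x)+x.
\end{equation}
The first two follow from the edge-isoperimetric inequality and complementation. The third holds because \(C_{n+1,k}=C_{n,k}\times\{0\}\) for \(k\leq2^n\).

\begin{theorem}\label{thm:exact}
If \(A\subset\{0,1\}^n\) has size \(2^t\) and excess \(\epsilon<1/2\), then there is a \(t\)-dimensional subcube \(C\) for which \(\delta=|A\Delta C|/|A|\) satisfies \(\delta<1/5\) and
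\[\delta\log(1/\delta)\leq T(\delta)\leq\epsilon.\]
\end{theorem}
\begin{proof}
Take \(C\) from Lemma \ref{lem:threefifths}. Then \(\delta\leq4/5\) and \(|B|=|D|=\delta2^{t-1}\). By the edge-isoperimetric inequality,
\[|\partial_CB|\geq2^tT(\delta/2),\qquad2e(D)\leq2e(C_{t,|D|})=t|D|-2^tT(\delta/2).\]
So (\ref{eq:split}) and (\ref{eq:takagi}) give
\[\epsilon\geq2T(\delta/2)-\delta=T(\delta).\]
It remains to show that \(T\geq1/2\) on \([1/5,4/5]\), and by symmetry it is enough to consider \(y\in[1/5,1/2]\). If \(y\geq1/4\), then \(T(y)\geq h(y)\geq1/2\). If \(y<1/4\), then \(0<1-4y\leq1/5\), so \(h(1-4y)\geq2(1-4y)\), and (\ref{eq:takagi}) gives
\[T(y)=2y+\tfrac14T(4y)\geq2y+\tfrac14h(1-4y)\geq\tfrac12.\qedhere\]
\end{proof}

\begin{remark}\label{rem:sharp}
Both the function \(T\) and the range of \(\epsilon\) are best possible. Given a dyadic rational \(\delta=k/2^{t-1}\leq1/4\), let
\[A=(C_{t,2^t-k}\times\{0\})\cup(C_{t,k}\times\{1\}),\qquad C=\{0,1\}^t\times\{0\}.\]
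Then \(|A\Delta C|=\delta|A|\), and the edge count above is exact, so \(\epsilon(A)=T(\delta)\). Any other subcube \(C'\) has \(|A\Delta C'|\geq(1/2-\delta)|A|\geq\delta|A|\). Moreover, the set \(S\) of Remark \ref{rem:majority} has excess exactly \(1/2\), and differs from every subcube in at least \(|S|/2\) points.
\end{remark}

\begin{corollary}\label{cor:ellis}
For every integer \(j\geq1\), we have \(f(2^{-j})=j2^{-j}\).
\end{corollary}
\begin{proof}
Remark \ref{rem:sharp} gives the upper bound, since \(T(2^{-j})=j2^{-j}\). Conversely, suppose that \(|A|\) is a power of 2 and that \(|A\Delta C|\geq2^{-j}|A|\) for all subcubes \(C\). As \(j2^{-j}\leq1/2\), we may assume that \(\epsilon(A)<1/2\). Theorem \ref{thm:exact} then gives \(\epsilon(A)\geq h(\delta)\) for some \(\delta\) with \(2^{-j}\leq\delta<1/5\), and \(h\) is increasing on \([0,1/5]\).
\end{proof}

We now return to sets of arbitrary excess, and look for subcubes in which they are much denser than Theorem \ref{thm:rough} guarantees. For a random point \(X\), put
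\[\nabla(X)=\sum_{xy}|\Prob(X=x)-\Prob(X=y)|,\]
where the sum is over the edges of \(Q_n\). If \(X\) is uniform on \(A\), this is \(|\partial A|/|A|\). For a random subcube \(\bC\) around \(X\), put
\[\nabla(X\mid\bC)=\sum_C\ \sum_{xy:\ x,y\in C}|\Prob(X=x,\bC=C)-\Prob(X=y,\bC=C)|.\]
This is the average of \(\nabla\) over the conditional distributions of \(X\) given \(\bC=C\), each computed inside the cube \(C\). We first show that it can be made \(O(\epsilon)\).

\begin{lemma}\label{lem:smooth}
If \(X\) is uniform on a set \(A\) of excess \(\epsilon\), then there is a random subcube \(\bC\) around \(X\) with
\[I(X;\bC)+\df(X,\bC)\leq\tfrac83\epsilon\quad\text{and}\quad\nabla(X\mid\bC)\leq15\epsilon.\]
\end{lemma}
\begin{proof}
Let \(\bC_0\) be given by Lemma \ref{lem:rough}, and let \(\pi\) be its distribution. We reweight it by one step of the Blahut--Arimoto iteration (see \cite{cover}). Put
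\[\omega(C)=\pi(C)|C|^{-1/2},\qquad\rho(x)=\sum_{C\ni x}\omega(C).\]
Then \(\rho>0\) on \(A\). Define \(\bC\) by \(\Prob(\bC=C\mid X=x)=\omega(C)/\rho(x)\) for \(C\ni x\).

Let \(\bD\) be any random subcube around \(X\) with values in the support of \(\pi\), and write \(q(\cdot\mid x)\) for its conditional distribution given \(X=x\). Then
\[\E\log\frac{q(\bD\mid X)}{\omega(\bD)}=I(X;\bD)+\tfrac12\E\dim\bD+\KL(\bD\,\|\,\pi).\]
Since relative entropy is non-negative, the left side is at least \(-\E\log\rho(X)\), with equality for \(\bD=\bC\). Comparing \(\bC\) with \(\bC_0\), we get
\[I(X;\bC)+\tfrac12\E\dim\bC\leq I(X;\bC_0)+\tfrac12\E\dim\bC_0.\]
By (\ref{eq:dim}), this proves the first assertion.

Let \(F\) be the set of fixed coordinates of \(\bC\), and let \(P\) be the set of directions of the edges of \(\partial A\) at \(X\). We claim that
\begin{equation}\label{eq:FP}
\nabla(X\mid\bC)\leq\E|F\Delta P|.
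\end{equation}
Consider the total contribution of an edge \(xy\) in direction \(j\). If \(x\in A\) and \(y\notin A\), it is \(\Prob(X=x,\,j\notin F)\). These contributions add up to \(\E|P\setminus F|\). If \(x,y\in A\), then for each \(C\) containing both points,
\[\Prob(X=x,\bC=C)-\Prob(X=y,\bC=C)=\frac{\omega(C)}{|A|}\left(\frac1{\rho(x)}-\frac1{\rho(y)}\right).\]
These differences all have the same sign, and \(\Prob(X=x)=\Prob(X=y)\). So the contribution is
\[|\Prob(X=x,\,j\notin F)-\Prob(X=y,\,j\notin F)|\leq\Prob(X=x,\,j\in F)+\Prob(X=y,\,j\in F).\]
The right sides add up to \(\E|F\setminus P|\), proving (\ref{eq:FP}).

To bound \(\E|F\setminus P|\), write \(X_{<j}=(X_1,\ldots,X_{j-1})\), and put
\[\gamma_j=\min_z\Prob(X_j=z\mid X_{<j}),\qquad a_j=\Prob(j\notin P\mid X_{<j}).\]
Then \(a_j\leq2\gamma_j\), and by the chain rule and (\ref{eq:excess}),
\[\epsilon=\sum_j\E[H_2(\gamma_j)-a_j].\]
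Condition on a value of \(X_{<j}\). If \(a_j\leq1/2\), the probability that \(j\in F\setminus P\) is at most \(a_j\), and \(a_j\leq\frac53(H_2(\gamma_j)-a_j)\) by (\ref{eq:gain}). If \(a_j>1/2\), then each value of \(X_j\) has probability at most \(3/4\). Since \(\bC\) determines \(X_j\) whenever \(j\in F\), the mutual information between \(X_j\) and \(\bC\) is then at least \(\log(4/3)>2/5\) times the probability that \(j\in F\). Averaging, and summing over \(j\), we get
\[\E|F\setminus P|\leq\tfrac53\epsilon+\tfrac52\sum_jI(X_j;\bC\mid X_{<j})=\tfrac53\epsilon+\tfrac52I(X;\bC).\]
Finally, \(\E|P|=n-H(X)+\epsilon\) and \(\E|F|=n-\E\dim\bC\). Using (\ref{eq:dim}), we conclude that
\begin{align*}
\E|F\Delta P|&=2\E|F\setminus P|+\E|P|-\E|F|\\
&\leq\tfrac{13}3\epsilon+4I(X;\bC)+\df(X,\bC)\leq15\epsilon.\qedhere
\end{align*}
\end{proof}

Our next aim is to make the deficiency an arbitrarily small multiple of \(\nabla(X)\). This needs a different auxiliary bit \(W\), which equals 1 with probability proportional to the square of the conditional bias of the coordinate being freed. The next lemma shows that such a bit reveals no more about any other coordinate than the freed coordinate did, provided that this is measured by the convex function
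\[\phi=\phi_1+2\phi_2,\qquad\phi_1(x)=|x|^{3/2},\qquad\phi_2(x)=1-\sqrt{1-x^2}.\]
Note that
\begin{equation}\label{eq:phi}
|x|^{3/2}+x^2\leq\phi(x)\leq3|x|\qquad(|x|\leq1).
\end{equation}

\begin{lemma}\label{lem:twobits}
Let \(c=2^{-8}\). Let \(\xi,\zeta\) be random variables with values in \(\{-1,1\}\), and let \(W\) be a random bit with \(\Prob(W=1\mid\xi)=c\,(\E[\zeta\mid\xi])^2\). Then
\[\E\,\phi(\E[\xi\mid W])\leq\E\,\phi(\E[\xi\mid\zeta]).\]
\end{lemma}
\begin{proof}
We may assume that \(\xi\) is not constant. Put
\[x=\E\xi,\quad\sigma=\sqrt{1-x^2},\quad a=\E[\zeta\mid\xi=1],\quad b=\E[\zeta\mid\xi=-1],\quad d=|a-b|.\]
If \(d=0\), both sides equal \(\phi(x)\), so assume that \(d>0\). The variables \(U=\E[\xi\mid\zeta]-x\) and \(V=\E[\xi\mid W]-x\) have mean zero. Put \(G_k(U)=\E\phi_k(x+U)-\phi_k(x)\geq0\), and define \(G_k(V)\) in the same way. We must show that
\begin{equation}\label{eq:goal}
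G_1(V)+2G_2(V)\leq G_1(U)+2G_2(U).
\end{equation}

We begin with \(G_2\). If \(P_+\) and \(P_-\) are the distributions of \(\zeta\) given \(\xi=1\) and \(\xi=-1\), then Bayes' rule gives
\[G_2(U)=\sigma\Big(1-\sum_z\sqrt{P_+(z)P_-(z)}\Big)=\frac\sigma2\sum_z\Big(\sqrt{P_+(z)}-\sqrt{P_-(z)}\Big)^2.\]
The corresponding formula holds for \(V\) and \(W\). On \((-1,1)\), the functions \(\sqrt{(1\pm s)/2}\) have derivative at least \(1/4\) in absolute value, while \(\sqrt{cs^2}\) and \(\sqrt{1-cs^2}\) are \(\sqrt c\)-Lipschitz. Hence
\begin{equation}\label{eq:G2}
G_2(U)\geq\sigma d^2/16,\qquad G_2(V)\leq c\sigma d^2.
\end{equation}

Next, put \(u=\E|U|\) and \(v=\E V^2\). We have \(\Cov(\xi,\zeta)=\sigma^2(a-b)/2\) and \(\Cov(\xi,W)=c\sigma^2(a^2-b^2)/2\). By the Cauchy--Schwarz inequality,
\[(a+b)^2\leq\Big(\frac{1+x}2a^2+\frac{1-x}2b^2\Big)\Big(\frac2{1+x}+\frac2{1-x}\Big)=\frac{4\,\E W}{c\sigma^2}.\]
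Since \(W\) takes only two values and \(0<\E W\leq1/2\), it follows that
\begin{equation}\label{eq:uv}
u\geq|\E[U\zeta]|=\frac{\sigma^2d}2,\qquad v=\frac{\Cov(\xi,W)^2}{\E W\,(1-\E W)}\leq2c\sigma^2d^2.
\end{equation}

To estimate \(G_1\), let \(R(y)=\phi_1(x+y)-\phi_1(x)-\phi_1'(x)y\), so that \(G_1(U)=\E R(U)\) and \(G_1(V)=\E R(V)\). For \(y\neq0\), reading \(0^{-1/2}\) as \(\infty\), we have
\[\tfrac38y^2(|x|+|y|)^{-1/2}\leq R(y)\leq\tfrac32\min\{y^2|x|^{-1/2},|y|^{3/2}\}.\]
The lower bound follows by integrating \(\phi_1''(s)=\frac34|s|^{-1/2}\) twice. The upper bound follows by integrating
\[|\phi_1'(x+s)-\phi_1'(x)|\leq\frac3{\sqrt2}\cdot\frac{|s|}{\sqrt{|x|+|x+s|}}\leq\frac3{\sqrt2}\cdot\frac{|s|}{\sqrt{\max\{|x|,|s|\}}},\]
which is checked separately for \(x\) and \(x+s\) of equal and of opposite signs. By the Cauchy--Schwarz and Jensen inequalities,
\begin{equation}\label{eq:G1}
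\begin{split}
G_1(U)&\geq\tfrac38u^2(|x|+u)^{-1/2}\geq\tfrac14\min\{u^2|x|^{-1/2},u^{3/2}\},\\
G_1(V)&\leq\tfrac32\min\{v|x|^{-1/2},v^{3/4}\}.
\end{split}
\end{equation}

If \(|x|\leq1/2\), then (\ref{eq:uv}) gives \(v\leq8cu^2/\sigma^2\leq u^2/16\). So \(G_1(V)\leq G_1(U)\) by (\ref{eq:G1}), while \(G_2(V)\leq G_2(U)\) by (\ref{eq:G2}). If \(|x|>1/2\), then (\ref{eq:uv}) and (\ref{eq:G1}) give \(G_1(V)\leq5c\sigma d^2\), and so
\[G_1(V)+2G_2(V)\leq7c\sigma d^2\leq2G_2(U).\]
In both cases (\ref{eq:goal}) holds.
\end{proof}

\begin{lemma}\label{lem:dense}
Let \(\lambda\geq1\) and \(\alpha=2^{-260\lambda}\). For every random point \(X\) of \(\{0,1\}^n\), there is a random subcube \(\bC\) around \(X\) with
\[\lambda\df(X,\bC)+\alpha\,\E(n-\dim\bC)\leq3\nabla(X).\]
\end{lemma}
\begin{proof}
Put \(m_j=\E[(-1)^{X_j}\mid X_{-j}]\), and
\[\Psi(X)=\sum_{j=1}^n\E\phi(m_j)+H(X)-n.\]
Since \(\sum_j\E|m_j|=\nabla(X)\), we have \(\Psi(X)\leq3\nabla(X)\) by (\ref{eq:phi}). We prove the lemma with \(\Psi(X)\) on the right side, by induction on \(n\). The case \(n=0\) is trivial.

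Write \(X=(Y,Z)\). For a random bit \(W\), let \(\Psi(Y\mid W)\) be the average of \(\Psi\) over the conditional distributions of \(Y\), that is,
\[\Psi(Y\mid W)=\sum_{j<n}\E\phi\big(\E[(-1)^{Y_j}\mid Y_{-j},W]\big)+H(Y\mid W)-(n-1).\]
Put \(m=m_n\), which is a function of \(Y\), and \(\theta=\E|m|^{3/2}\). The standard inequality \(H_2((1+s)/2)\geq1-s^2\) and (\ref{eq:phi}) give
\begin{equation}\label{eq:last}
1-H(Z\mid Y)\leq\E m^2\leq\E\phi(m)-\theta.
\end{equation}

Suppose first that \(\theta\geq\alpha\). Since \(H(Z)\geq H(Z\mid Y)\), we have
\[\Psi(X)-\Psi(Y\mid Z)=\E\phi(m)+H(Z)-1\geq\theta\geq\alpha.\]
Fix the last coordinate, taking \(\bC'\) from the induction hypothesis. The codimension goes up by 1, and by (\ref{eq:fix}) the deficiency is unchanged, so we are done.

Suppose now that \(\theta<\alpha\). Let \(W\) be a random bit with \(\Prob(W=1\mid Y)=w\), where \(w=2^{-8}m^2\). For each \(j<n\), condition on \(Y_{-j}\) and apply Lemma \ref{lem:twobits} with \(\xi=(-1)^{Y_j}\) and \(\zeta=(-1)^Z\). This gives
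\[\E\phi\big(\E[(-1)^{Y_j}\mid Y_{-j},W]\big)\leq\E\phi(m_j).\]
Also \(H(X)-H(Y\mid W)=H(Z\mid Y)+I(Y;W)\). Hence, by (\ref{eq:last}),
\[\Psi(X)-\Psi(Y\mid W)\geq\theta+I(Y;W).\]
Free the last coordinate using \(W\), again taking \(\bC'\) from the induction hypothesis. The codimension is unchanged, and by (\ref{eq:free}) and (\ref{eq:last}) the deficiency goes up by at most \(\E m^2\). So it is enough to prove that
\begin{equation}\label{eq:pay}
\lambda\E m^2\leq\theta+I(Y;W).
\end{equation}

We may assume that \(\bar w:=\E w>0\). Note that \(\bar w\leq2^{-8}\theta<2^{-8}\alpha\). We have \(I(Y;W)=\E k\), where
\[k=w\log\frac w{\bar w}+(1-w)\log\frac{1-w}{1-\bar w}\geq\max\Big\{0,\ w\log\frac w{e\bar w}\Big\}.\]
If \(|m|\leq\lambda^{-2}\), then \(\lambda m^2\leq|m|^{3/2}\). If \(|m|>\lambda^{-2}\), then, using \(e\lambda^4\leq2^{4\lambda}\), we have
\[\frac w{e\bar w}\geq\frac1{e\lambda^4\alpha}\geq2^{256\lambda},\]
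so \(k\geq256\lambda w=\lambda m^2\). Thus \(\lambda m^2\leq|m|^{3/2}+k\) always, and taking expectations proves (\ref{eq:pay}).
\end{proof}

Combining Lemmas \ref{lem:smooth} and \ref{lem:dense} gives our main result on sets of large excess.

\begin{theorem}\label{thm:dense}
There is an absolute constant \(K\) such that the following holds. Let \(A\subset\{0,1\}^n\) have excess \(\epsilon\), and let \(\eta,\delta\in(0,1]\).
\begin{enumerate}
\item There is a subcube \(C\) with
\[|A\cap C|\geq2^{-\eta\epsilon}|C|\quad\text{and}\quad|A\cap C|\geq2^{-2^{K/\eta}\epsilon}|A|.\]
\item All but at most \(\delta|A|\) points of \(A\) can be covered by at most
\[2^{2^{K/(\eta\delta)}\epsilon+2/\delta}\]
subcubes \(C\), each satisfying \(|A\cap C|\geq2^{-\eta\epsilon}|C|\).
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that \(\epsilon>0\), as otherwise \(A\) is a subcube. Let \(X\) be uniform on \(A\), let \(\lambda\geq1\), and put \(\alpha=2^{-260\lambda}\). Take \(\bC\) from Lemma \ref{lem:smooth}. For each value \(C\) of \(\bC\), apply Lemma \ref{lem:dense} inside the cube \(C\) to the conditional distribution of \(X\). We obtain a random subcube \(\bD\subset\bC\) around \(X\). Since \(H(X\mid\bD)\geq H(X\mid\bC,\bD)\), it satisfies
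\[\lambda\df(X,\bD)+\alpha\,\E(\dim\bC-\dim\bD)\leq3\nabla(X\mid\bC)\leq45\epsilon.\]
Applying (\ref{eq:dim}) to both \(\bC\) and \(\bD\) gives
\[I(X;\bD)\leq I(X;\bC)+\df(X,\bD)+\E(\dim\bC-\dim\bD).\]
Since \(\alpha\leq1\leq\lambda\), we conclude that
\begin{equation}\label{eq:final}
\df(X,\bD)\leq45\epsilon/\lambda,\qquad I(X;\bD)\leq48\epsilon/\alpha.
\end{equation}

For part 1, take \(\lambda=100/\eta\). By (\ref{eq:tosets}) and (\ref{eq:final}), some value \(C\) of \(\bD\) satisfies
\[\lambda\log\frac{|C|}{|A\cap C|}+\alpha\log\frac{|A|}{|A\cap C|}\leq100\epsilon.\]
Both terms are non-negative, so each is at most \(100\epsilon\), which gives the result.

For part 2, take \(\lambda=100/(\eta\delta)\). Let \(\mathcal G\) be the family of subcubes \(C\) with \(|A\cap C|\geq2^{-\eta\epsilon}|C|\). By (\ref{eq:tosets}), (\ref{eq:final}) and Markov's inequality, \(\Prob(\bD\notin\mathcal G)\leq\delta/2\). Let \(R\subset A\) with \(|R|>\delta|A|\), and put \(s=\max_{C\in\mathcal G}|R\cap C|/|A|\). The event that \(X\in R\cap\bD\) and \(\bD\in\mathcal G\) has probability at least \(\delta/2\). If \(X\) and \(\bD\) were independent, with the same marginals, it would have probability at most \(s\). The data processing inequality for relative entropy therefore gives
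\[I(X;\bD)\geq\tfrac\delta2\log(1/s)-1.\]
Thus some member of \(\mathcal G\) contains at least \(|A|/N\) points of \(R\), where \(\log N=96\epsilon/(\alpha\delta)+2/\delta\). Choose such subcubes greedily, with \(R\) the set of uncovered points. After at most \(N\) steps, at most \(\delta|A|\) points remain.
\end{proof}

\begin{corollary}\label{cor:kk}
Let \(L\geq1\) and \(0<\theta\leq1\). If \(A\subset\{0,1\}^n\) has measure \(p>0\) and \(|\partial A|\leq L|A|\log(1/p)\), then there is a subcube \(C\) of codimension at most \(L2^{KL/\theta}\log(1/p)\) with
\[\frac{|A\cap C|}{|C|}\geq p^\theta.\]
If \(A\) is increasing, all the fixed coordinates of \(C\) may be taken to equal 1.
\end{corollary}
\begin{proof}
The excess \(\epsilon\) of \(A\) is at most \((L-1)\log(1/p)\). Apply part 1 of Theorem \ref{thm:dense} with \(\eta=\theta/L\). The density of \(A\) in \(C\) is at least \(p^\theta\), and the codimension of \(C\) is at most
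\[n-\log|A\cap C|\leq\log(1/p)+2^{KL/\theta}\epsilon\leq L2^{KL/\theta}\log(1/p).\]
If \(A\) is increasing, changing a fixed 0 to a fixed 1 does not decrease the density.
\end{proof}

For \(p\leq1/2\) we have \(\sqrt p\geq\sqrt2\,p\). The case \(\theta=1/2\) therefore proves the density increment conjectures of Kahn and Kalai and of Ellis, as stated in the Introduction, with \(\delta=\sqrt2-1\) for every \(L\).

\begin{remark}
Part 1 of Theorem \ref{thm:dense} is best possible, up to the value of \(K\). We use dual tribes, as in \cite{kellerlifshitz}, but allow the number of tribes to vary. Let \(\eta\leq1/8\), let \(w=\lfloor1/(4\eta)\rfloor\), and let
\[A=(\{0,1\}^w\setminus\{0\})^r.\]
The excess \(\epsilon\) of \(A\) is a positive multiple of \(r\), and \(\epsilon\leq rw/(2^w-1)\leq2rw2^{-w}\). Thus \(\eta\epsilon\leq r2^{-w}/2\). Suppose that \(|A\cap C|\geq2^{-\eta\epsilon}|C|\), and that exactly \(k\) of the \(r\) blocks contain no fixed coordinate of \(C\). The density of \(A\) in \(C\) is at most \((1-2^{-w})^k\leq2^{-k2^{-w}}\), so \(k\leq r/2\). Each of the other blocks contributes a factor of at most \(2^{w-1}/(2^w-1)\leq2/3\) to \(|A\cap C|/|A|\). Hence
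\[\log\frac{|A|}{|A\cap C|}\geq\frac r4\geq\frac{2^w}{8w}\,\epsilon,\]
which is \(2^{\Omega(1/\eta)}\epsilon\) as \(\eta\to0\).
\end{remark}

\section{Conclusion and Open Problems}
We have not determined the best constant in Theorem \ref{thm:rough}. By Remark \ref{rem:majority}, it lies between \(4\log(4/3)\) and \(8/3\).

\begin{question}
Does every set \(A\) of excess \(\epsilon\) satisfy \(|A\cap C|^2\geq(3/4)^{4\epsilon}|A||C|\) for some subcube \(C\)?
\end{question}

Theorem \ref{thm:exact} and Remark \ref{rem:sharp} determine Ellis's function \(f\) on all of \((0,1/2]\). For \(\delta\leq1/4\) it is the infimum of \(T\) over the dyadic rationals in \([\delta,1/4]\), and for \(1/4\leq\delta\leq1/2\) it equals \(1/2\). His question about \(\delta>1/2\) is not answered here. Nor do we address the conjecture of Ellis, Keller and Lifshitz \cite{ekl} that their bound \(O(l)\) can be replaced by \(2l\).

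Kahn and Kalai formulated their conjecture for all biased product measures, whereas Corollary \ref{cor:kk} concerns only the uniform one. It would be interesting to find an analogue of Lemma \ref{lem:dense} that remains effective as the bias tends to zero. For the uniform measure, a quantitative problem remains.

\begin{question}
If an increasing set of measure \(p\leq1/2\) satisfies (\ref{eq:kk}), must it have density at least \(\sqrt p\) in a subcube of codimension \(L^{O(1)}\log(1/p)\)?
\end{question}

\end{document}
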